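\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage[height=22.5cm, width=15.5cm]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Manifolds associated with non-convex affine tori]{Compact complex
manifolds without subvarieties associated with non-convex affine tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

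\begin{abstract}
Combining number fields with non-convex affine structures on real tori, we
obtain infinitely many complex structures without divisors on every
Oeljeklaus--Toma manifold with $b_1\geq2$. In each dimension $n\geq4$ this gives
infinitely many rigid, mutually diffeomorphic manifolds which have no proper
subvarieties of positive dimension although their canonical bundle is not
pseudoeffective.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that two basic facts about compact complex
surfaces without curves have no counterpart in higher dimensions.

The first one is Bogomolov's theorem \cite{Bog,LYZ,Tel}: a surface without
curves which has $b_1=1$ and $b_2=0$ is one of the surfaces found by
Inoue~\cite{In}. Higher-dimensional versions of these are now available, thanks
to Oeljeklaus and Toma~\cite{OT} for the type $S_M$ and to Miebach and
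Oeljeklaus~\cite{MO} for the type $S_N^{(+)}$. One would like to know whether
they, too, are characterized by their topology and the absence of subvarieties.
Kanda~\cite{Kan} observed that the smooth manifold underlying an
Oeljeklaus--Toma manifold may carry several rigid complex structures. His
structures are finite in number and are all of Oeljeklaus--Toma type.

The second fact concerns the canonical bundle. If it is not pseudoeffective, then
a projective or compact K\"ahler manifold is covered by rational curves
\cite{BDPP,Ou}. Hopf surfaces show that this fails in the non-K\"ahler case, but
they still contain elliptic curves. Granting the announced proof of the global
spherical shell conjecture~\cite{OAI}, a surface without curves is a torus, a K3
surface or an Inoue surface, and thus has pseudoeffective canonical bundle. So
one could hope that the failure of pseudoeffectivity is always accompanied by
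\emph{some} subvariety.

We answer both questions in the negative.

\begin{thm*}
Let $K$ be a number field with $s\geq2$ real and $2t\geq2$ non-real embeddings,
and let $X(K,U)$ be an associated Oeljeklaus--Toma manifold, of dimension
$n=s+t$. There are pairwise non-biholomorphic compact complex manifolds
$X_1,X_2,\dotsc$, all diffeomorphic to $X(K,U)$, with the following properties.
\begin{enumerate}
\item $X_k$ is a complex affine manifold without hypersurfaces and has the same
Hodge numbers as $X(K,U)$. It is infinitesimally rigid if $K=\mbb{Q}(U)$.
\item Neither the canonical bundle of $X_k$ nor its dual is pseudoeffective.
Moreover, $X_k$ is not locally conformally K\"ahler, and its universal covering
is not holomorphically convex.
\item If $s\geq3$, then $X_k$ contains no curves.
\item If $s\geq3$ and $K=\mbb{Q}(u)$ for all $u\in U\setminus\{1\}$, then every
proper analytic subset of $X_k$ is finite.
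\end{enumerate}
The hypotheses of {\rm(4)} can be satisfied in every dimension $n\geq4$.
\end{thm*}

The manifold $X(K,U)$ is a torus bundle over the real affine torus
$U\backslash(\mbb{R}^{>0})^s$. We keep the holonomy of this affine torus, but let
its developing map wind $k$ times around a subspace of codimension two. Such
affine tori are classical, see \cite{NY,Ben}, and the operation is analogous to
the grafting of projective structures~\cite{Gol}. Non-standard complex structures
on solv-manifolds were found earlier by other methods, for instance on real
tori~\cite{Som} and, with non-Stein universal covering, among the deformations
of parallelizable manifolds~\cite{Nak}.

Three questions remain open. We do not know whether $X_k$ contains curves if
$s=2$, which is why dimension three is missing in the last statement. We show
that the rigid $X_k$ cannot be joined by a family over a connected manifold, but
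we do not exclude chains of such families. Finally, we do not obtain new complex
structures on the manifolds of~\cite{MO}, see Section~\ref{Subs:Extensions}.

\section{The construction}

We begin by fixing the arithmetic notation. In Section~\ref{Subs:Tori} we
describe the affine tori which serve as base spaces, and in
Section~\ref{Subs:Complex} we define the complex manifolds lying over them.

\subsection{Number fields and admissible groups of units}

Let $K$ be a number field of degree $m=s+2t$ with $s\geq2$ and $t\geq1$, and put
$n:=s+t$. Let $\sigma_1,\dotsc,\sigma_s$ be its real embeddings, and choose one
embedding $\sigma_{s+1},\dotsc,\sigma_n$ from each pair of non-real ones. The map
$\sigma=(\sigma_1,\dotsc,\sigma_n)$ sends $\mathcal{O}_K$ onto a lattice in
$E:=\mbb{R}^s\times\mbb{C}^t$. The characters of the torus
$T:=E/\sigma(\mathcal{O}_K)$ are the functions $\exp(2\pi i\langle\xi,x\rangle)$,
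where $\xi$ runs through the inverse different of $K$ and
\begin{equation*}
\langle\xi,x\rangle=\sum_{j\leq s}\sigma_j(\xi)x_j+
\sum_{j>s}\bigl(\sigma_j(\xi)x_j+\ol{\sigma_j(\xi)x_j}\bigr).
\end{equation*}
The norms of the non-zero elements of a fractional ideal are bounded away from
zero. Hence there is $c>0$ with
\begin{equation}\label{Eqn:Liouville}
|\sigma_j(\xi)|\geq c\,\|\sigma(\xi)\|^{1-m}
\end{equation}
for all $j$ and all such $\xi\neq0$. In particular, each of the $n$ factors of
$E$ has dense image in $T$.

For a totally positive unit $u$ we write
$\ell(u):=(\log\sigma_1(u),\dotsc,\log\sigma_s(u))$. A group $U$ of totally
positive units is \emph{admissible} if $\ell$ maps it isomorphically onto a
lattice in $\mbb{R}^s$. Such groups exist by Dirichlet's theorem, and we fix
one. The group $\Gamma:=U\ltimes\mathcal{O}_K$ acts on $\mbb{C}^n$ by
\begin{equation}\label{Eqn:Action}
z_j\mapsto\sigma_j(u)z_j+\sigma_j(a),\qquad j=1,\dotsc,n.
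\end{equation}
Let $\mbb{H}$ be the upper half plane. The action on $\mbb{H}^s\times\mbb{C}^t$
is free, proper and cocompact, and its quotient is the Oeljeklaus--Toma manifold
$X(K,U)$, see~\cite{OT}.

Two remarks will be used repeatedly. The elements of $U$ have norm one, so that
\begin{equation}\label{Eqn:Norm}
\sigma_1\dotsm\sigma_s\,|\sigma_{s+1}|^2\dotsm|\sigma_n|^2=1\quad\text{on }U.
\end{equation}
Moreover, the commutator group of $\Gamma$ contains the ideals
$(u-1)\mathcal{O}_K$, which have finite index for $u\neq1$. Thus every
homomorphism $\Gamma\to\mbb{R}^{>0}$ factors through $U$, and $b_1(X(K,U))=s$.

\subsection{Non-convex affine tori with holonomy $U$}\label{Subs:Tori}

Let $P$ be the universal covering of $\mbb{R}^2\setminus\{0\}$, with polar
coordinates $r>0$ and $\theta\in\mbb{R}$, and put
\begin{equation*}
B:=P\times(\mbb{R}^{>0})^{s-2}.
\end{equation*}
The functions $y_1=r\cos\theta$ and $y_2=r\sin\theta$, together with the
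coordinates $y_3,\dotsc,y_s$ of the second factor, define a local diffeomorphism
$y\colon B\to\mbb{R}^s$. Lines and convex functions on $B$ are understood with
respect to these local coordinates. We call the hypersurfaces
$\{\theta=j\pi/2\}$, $j\in\mbb{Z}$, the \emph{walls} of $B$, and the components
of their complement the \emph{chambers}.

The action of $v\in\mbb{R}^s$ by $y_j\mapsto e^{v_j}y_j$ lifts to an action
$b\mapsto v\cdot b$ on $B$. Since $\mbb{R}^s$ is connected, this action preserves
each wall and each chamber, and it commutes with the deck transformation
$\delta\colon\theta\mapsto\theta+2\pi$.

Choose a linear form $\nu(v)=\sum\nu_jv_j$ on $\mbb{R}^s$ such that
\begin{equation*}
\nu\bigl(\ell(U)\bigr)=\mbb{Z}\qquad\text{and}\qquad\nu_1\nu_2<0.
\end{equation*}
This is possible because every non-empty open cone contains a primitive vector
of the lattice dual to $\ell(U)$. The hyperplane $A:=\ker\nu$ contains the vector
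\begin{equation*}
\alpha=(\alpha_1,\alpha_2,0,\dotsc,0):=(|\nu_2|,|\nu_1|,0,\dotsc,0).
\end{equation*}
Along the flow $\tau\mapsto(\tau\alpha)\cdot b$ the derivative of $\log r$ equals
$\alpha_1\cos^2\theta+\alpha_2\sin^2\theta$, which lies between two positive
constants. As the flow does not cross the walls, we obtain the following.

\begin{lem}\label{Lem:lines}
Let $L\subset B$ be a subset on which $y_3,\dotsc,y_s$ are constant, $\theta$ is
bounded and $r\geq1$. Then every $b\in L$ can be written as
$b=(\tau\alpha)\cdot b'$, where $b'$ lies in a fixed compact set and
\begin{equation*}
\frac{\log r(b)}{\max(\alpha_1,\alpha_2)}\leq\tau\leq
\frac{\log r(b)}{\min(\alpha_1,\alpha_2)}.
\end{equation*}
\end{lem}

The lemma applies in particular to the complete line
\begin{equation*}
L_0:=\{0<\theta<\pi,\ y_2=y_3=\dotsb=y_s=1\}.
\end{equation*}

Now fix an integer $k\geq1$ and let $U$ act on $B$ by
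\begin{equation*}
ub:=\delta^{k\nu(\ell(u))}\bigl(\ell(u)\cdot b\bigr).
\end{equation*}
Whatever the value of $k$, we have $y_j(ub)=\sigma_j(u)y_j(b)$.

\begin{prop}\label{Prop:phi}
There is a diffeomorphism
$\varphi=(\varphi_1,\dotsc,\varphi_s)\colon B\to\mbb{R}^s$ such that
\begin{equation*}
\varphi(ub)=\varphi(b)+\ell(u)\quad\text{and}\quad
\varphi(v\cdot b)=\varphi(b)+v
\end{equation*}
for all $u\in U$ and $v\in A$. In particular, $U\backslash B$ is an
$s$-dimensional torus.
\end{prop}

\begin{proof}
The projection of $A$ to the last $s-2$ coordinates is surjective with kernel
$\mbb{R}\alpha$. Together with the formula for the derivative of $\log r$, this
shows that $A$ acts freely and that each orbit meets the curve
$\{r=y_3=\dotsb=y_s=1\}$ transversally in exactly one point. Thus $B$ is a
principal $A$-bundle over this curve, which we identify with $\mbb{R}$ by means
of $\theta$.

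Choose $u_1\in U$ with $\nu(\ell(u_1))=1$. It commutes with $A$ and therefore
induces a diffeomorphism $g$ of $\mbb{R}$. Looking at the walls, we see that
$g(\theta)=\theta+2\pi k$ for $\theta\in\frac{\pi}{2}\mbb{Z}$. Hence $g$ is
increasing and has no fixed point, so that $\langle g\rangle\backslash\mbb{R}$ is
a circle. The principal $A$-bundle $\langle u_1\rangle\backslash B$ over this
circle has a smooth section. Lifting it, we get a curve $c\colon\mbb{R}\to B$
with $c(\tau+1)=u_1c(\tau)$ for which $(v,\tau)\mapsto v\cdot c(\tau)$ is a
diffeomorphism $A\times\mbb{R}\to B$. We put
\begin{equation*}
\varphi\bigl(v\cdot c(\tau)\bigr):=v+\tau\ell(u_1).
\end{equation*}
This map has the required properties, since $U$ is generated by $u_1$ and by the
elements $u$ with $\ell(u)\in A$.
\end{proof}

\subsection{The complex manifolds $X_k$}\label{Subs:Complex}

On $\wt{X}:=B\times E$ we consider the functions
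\begin{equation*}
z_j(b,x):=x_j+iy_j(b)\quad(j\leq s),\qquad z_j(b,x):=x_j\quad(j>s).
\end{equation*}
They define a local diffeomorphism $z\colon\wt{X}\to\mbb{C}^n$, by which we pull
back the complex structure. Let $\Gamma$ act on $\wt{X}$ by
\begin{equation*}
(u,a)(b,x):=\bigl(ub,\sigma(u)x+\sigma(a)\bigr),
\end{equation*}
the product in $E$ being taken componentwise. The map $z$ is equivariant with
respect to~\eqref{Eqn:Action}, so this action is holomorphic.

\begin{prop}
The quotient $X_k:=\Gamma\backslash\wt{X}$ is a compact complex affine manifold
which is diffeomorphic to $X(K,U)$.
\end{prop}

\begin{proof}
By Proposition~\ref{Prop:phi}, the map
\begin{equation*}
(b,x)\mapsto\bigl(x_1+ie^{\varphi_1(b)},\dotsc,x_s+ie^{\varphi_s(b)},
x_{s+1},\dotsc,x_n\bigr)
\end{equation*}
is a $\Gamma$-equivariant diffeomorphism from $\wt{X}$ onto
$\mbb{H}^s\times\mbb{C}^t$. The affine charts are given by $z$.
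\end{proof}

\section{Properties of the manifolds $X_k$}

Most of our arguments take place on the intermediate covering
$\wh{X}:=B\times T$ of $X_k$, whose deck group is $U$. The torus $T$ acts
holomorphically on $\wh{X}$ and is normalized by $U$, so that averaging over $T$
commutes with $U$. The $T$-orbits are generic submanifolds, because $E$ spans
$\mbb{C}^n$ over $\mbb{C}$. Consequently,
\begin{equation}\label{Eqn:Generic}
\text{no proper analytic subset of $\wh{X}$ contains a $T$-orbit.}
\end{equation}
For a character $\rho\colon U\to\mbb{C}^*$, let $\mathcal{L}_\rho$ be the flat
line bundle on $X_k$ whose sections are the functions $f$ on $\wh{X}$ with
$f\circ u=\rho(u)f$. The tangent bundle is
$\Theta=\mathcal{L}_{\sigma_1}\oplus\dotsb\oplus\mathcal{L}_{\sigma_n}$.

\subsection{The walls and the biholomorphic type}

The integer $k$ can be read off from the complex structure.

\begin{prop}\label{Prop:distinct}
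The manifolds $X_k$, $k\geq1$, are pairwise non-biholomorphic.
\end{prop}

\begin{proof}
Let $\mathcal{H}$ be the set of non-constant real pluriharmonic functions $h$ on
$\wt{X}$ which satisfy $h\circ\gamma=\chi(\gamma)h$ for some homomorphism
$\chi\colon\Gamma\to\mbb{R}^{>0}$. Such a function descends to $\wh{X}$. The
operator $\partial^2/\partial z_n\partial\ol{z}_n$ annihilates $h$ and multiplies
its $\xi$-th Fourier coefficient by $-4\pi^2|\sigma_n(\xi)|^2$. Therefore $h$ is
$T$-invariant. Being pluriharmonic, it is then an affine function of $y$. The
characters $1,\sigma_1,\dotsc,\sigma_s$ of $U$ are distinct, so $\mathcal{H}$
consists of the non-zero multiples of $y_1,\dotsc,y_s$.

The union of the zero sets of these functions is the preimage of the walls. Its
image $\Sigma\subset X_k$ is thus defined in terms of the complex manifold $X_k$
alone. Now $u\in U$ shifts the sequence of chambers by $4k\nu(\ell(u))$. Hence
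$X_k\setminus\Sigma$ has exactly $4k$ connected components.
\end{proof}

\begin{prop}
The universal covering $\wt{X}$ is not holomorphically convex.
\end{prop}

\begin{proof}
As a Riemann domain over $\mbb{C}^n$, the manifold $\wt{X}$ has no compact
analytic subset of positive dimension. If it were holomorphically convex, it
would be Stein, and by Oka's theorem $-\log d$ would be plurisubharmonic for the
Euclidean boundary distance $d=\min(r,y_3,\dotsc,y_s)$. Taking $y_2=1$ and
$y_3,\dotsc,y_s$ large, we would find that $-\log(1+y_1^2)$ is convex near
$y_1=0$, which is false.
\end{proof}

\subsection{Dolbeault cohomology and rigidity}

For $J\subset\{s+1,\dotsc,n\}$ we write $\ol{\sigma}_J$ for the character
$\prod_{j\in J}\ol{\sigma}_j$ of $U$.

\begin{prop}\label{Prop:Dolbeault}
For every character $\rho$ of $U$ we have
\begin{equation*}
\dim H^q(X_k,\mathcal{L}_\rho)=\sum_{J:\ \ol{\sigma}_J=\rho}\binom{s}{q-|J|}.
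\end{equation*}
\end{prop}

\begin{proof}
The Dolbeault complex of $\mathcal{L}_\rho$ consists of the $(0,q)$-forms $\beta$
on $\wh{X}$ with $u^*\beta=\rho(u)\beta$. It is the direct sum of the subcomplex
of $T$-invariant forms and the subcomplex of forms with vanishing $T$-average.

Let $V=\partial/\partial\ol{z}_n$ act on the coefficients of forms. It multiplies
the $\xi$-th Fourier coefficient by $2\pi i\,\ol{\sigma_n(\xi)}$.
By~\eqref{Eqn:Liouville} it is invertible on smooth forms of average zero. We
have $\ol{\partial}\iota_V+\iota_V\ol{\partial}=V$. Moreover, $\iota_VV^{-1}$
commutes with $U$, because each $u\in U$ rescales $V$ by a constant. So the
second subcomplex is acyclic.

A $T$-invariant form can be written as $\sum_J\beta_J\wedge d\ol{z}_J$, where
$\beta_J$ involves only $d\ol{z}_1,\dotsc,d\ol{z}_s$ and has coefficients defined
on $B$. Substituting $dy_j$ for $\frac{i}{2}d\ol{z}_j$, $j\leq s$, turns
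$\ol{\partial}$ into the exterior derivative on $B$. The equivariance condition
reads $u^*\beta_J=(\rho/\ol{\sigma}_J)(u)\beta_J$. For each $J$ we thus obtain
the de Rham complex of a local system of rank one on the torus $U\backslash B$.
Its cohomology is zero unless the system is trivial, in which case it is the
cohomology of the torus.
\end{proof}

The same computation is valid with $(\mbb{R}^{>0})^s$ in place of $B$, that is,
for $X(K,U)$, whose Dolbeault cohomology and rigidity were studied in
\cite{OtT,APV}. Since $\Omega^p$ is a direct sum of bundles $\mathcal{L}_\rho$,
we conclude that $X_k$ and $X(K,U)$ have the same Hodge numbers.

\begin{cor}
If $K=\mbb{Q}(U)$, then $H^0(X_k,\Theta)=H^1(X_k,\Theta)=0$. For $k\neq k'$ the
manifolds $X_k$ and $X_{k'}$ are then not fibers of one proper holomorphic
submersion onto a connected complex manifold.
\end{cor}

\begin{proof}
Distinct embeddings of $K$ restrict to distinct non-trivial characters of $U$.
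Hence $\sigma_j\neq\ol{\sigma}_J$ whenever $|J|\leq1$, which gives the first
claim. In a family over a connected manifold, the locus where $H^1(\Theta)$
vanishes is the complement of an analytic subset and is therefore connected. The
family is locally trivial over this locus, so the second claim follows from
Proposition~\ref{Prop:distinct}.
\end{proof}

\subsection{Hypersurfaces and the algebraic dimension}

Let $S=i\sum S_{jl}\,dz_j\wedge d\ol{z}_l$ be a closed, real, $T$-invariant
$(1,1)$-current on $\wh{X}$. Its coefficients are distributions on $B$, and
$\partial S_{jl}/\partial z_h$ is symmetric in $j$ and $h$. It follows that
\begin{equation}\label{Eqn:Closed}
S_{jj}\text{ is constant for }j>s,\qquad
\frac{\partial S_{jl}}{\partial y_h}=\frac{\partial S_{hl}}{\partial y_j}
\text{ for }h,j,l\leq s.
\end{equation}
For $X(K,U)$ the next statement is due to Battisti and Oeljeklaus~\cite{BO}.

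\begin{prop}
The manifold $X_k$ contains no complex hypersurface. In particular, it has
algebraic dimension zero.
\end{prop}

\begin{proof}
Suppose that $\wh{Y}\subset\wh{X}$ is the preimage of a hypersurface, and let $S$
be the $T$-average of the integration current $[\wh{Y}]$.
By~\eqref{Eqn:Norm} there is $j>s$ such that $|\sigma_j|$ is non-trivial on $U$.
Since $S$ is $U$-invariant, the constant $S_{jj}$ is zero. The corresponding
coefficient of $[\wh{Y}]$ is a positive measure with average $S_{jj}$, so it
vanishes as well. This means that $\partial/\partial z_j$ is tangent to
$\wh{Y}$. Then $\wh{Y}$ is invariant under a dense subgroup of $T$, hence under
$T$, contradicting~\eqref{Eqn:Generic}.
\end{proof}

\subsection{The canonical bundle and locally conformally K\"ahler metrics}

The canonical bundle of $X(K,U)$ is semipositive, and $X(K,U)$ is locally
conformally K\"ahler when $t=1$, see~\cite{OT}. Both properties are destroyed by
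the complete line $L_0\subset B$. Recall that a line bundle is
\emph{pseudoeffective} if it has a singular Hermitian metric with
plurisubharmonic local weights.

\begin{prop}\label{Prop:psef}
Let $\lambda$ be the linear form on $\mbb{R}^s$ with
$\log|\rho|=\lambda\circ\ell$. If $\mathcal{L}_\rho$ is pseudoeffective, then
$\lambda(\alpha)=0$.
\end{prop}

\begin{proof}
There is a locally integrable plurisubharmonic function $\psi$ on $\wh{X}$ with
$\psi\circ u=\psi+\lambda(\ell(u))$. After averaging over $T$, we may regard
$\psi$ as a locally convex function on $B$. The expression
$\psi(v\cdot b)-\lambda(v)$ is locally convex in $b$, and it is periodic in
$v\in A$ with respect to the lattice $A\cap\ell(U)$ of $A$. Averaging it over
$v$, we can assume that
\begin{equation*}
\psi(v\cdot b)=\psi(b)+\lambda(v)\quad\text{for all }v\in A.
\end{equation*}
By Lemma~\ref{Lem:lines}, we have $\psi=\tau\lambda(\alpha)+O(1)$ on $L_0$, where
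$\tau$ is comparable to $\log(1+y_1^2)$. A convex function of sublinear growth on
$\mbb{R}$ is constant. Since $\tau$ is unbounded on $L_0$, we get
$\lambda(\alpha)=0$.
\end{proof}

\begin{cor}\label{Cor:canonical}
Neither $K_{X_k}$ nor $K_{X_k}^{-1}$ is pseudoeffective.
\end{cor}

\begin{proof}
We have $K_{X_k}^{-1}=\mathcal{L}_\rho$ with $\rho=\sigma_1\dotsm\sigma_n$.
By~\eqref{Eqn:Norm} the associated linear form is
$\frac{1}{2}(v_1+\dotsb+v_s)$, and it does not vanish at $\alpha$.
\end{proof}

\begin{prop}
The manifold $X_k$ is not locally conformally K\"ahler.
\end{prop}

\begin{proof}
Otherwise there is a K\"ahler form $S$ on $\wt{X}$ with
$\gamma^*S=\chi(\gamma)S$ for a homomorphism $\chi\colon\Gamma\to\mbb{R}^{>0}$.
It descends to $\wh{X}$, and we may assume that it is $T$-invariant. The first
part of~\eqref{Eqn:Closed} gives $\chi=|\sigma_j|^2$ for all $j>s$. Thus
$\log\chi=\lambda\circ\ell$ with $\lambda(v)=-(v_1+\dotsb+v_s)/t$, and
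$\lambda(\alpha)<0$.

By the second part of~\eqref{Eqn:Closed}, the Riemannian metric
$g=\sum_{j,l\leq s}\re S_{jl}\,dy_j\,dy_l$ is the Hessian of a function $\psi$ on
the simply-connected manifold $B$. It satisfies $u^*g=\chi(u)g$. Replacing $g$ by
the average of $e^{-\lambda(v)}v^*g$ over $A/(A\cap\ell(U))$, we achieve
$v^*g=e^{\lambda(v)}g$ for $v\in A$. If $D$ denotes the vector field defined by
$\alpha$, then $(D-\lambda(\alpha))\psi$ is an affine function. The eigenvalues
of $D-\lambda(\alpha)$ on the space of affine functions are positive. Hence,
after adding an affine function to $\psi$, we have $D\psi=\lambda(\alpha)\psi$.
Lemma~\ref{Lem:lines} now shows that $\psi$ is bounded on $L_0$, which is
impossible for a strictly convex function.
\end{proof}

\subsection{Curves in the case $s\geq3$}

From now on we assume $s\geq3$. Then $z_s$ takes its values in $\mbb{H}$. The
form $d^c\log y_s$ is $\Gamma$-invariant, so
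\begin{equation*}
\omega:=-dd^c\log y_s
\end{equation*}
is an exact form on $X_k$. It is a positive multiple of
$iy_s^{-2}dz_s\wedge d\ol{z}_s$. Exact semipositive forms were used to study the
subvarieties of $X(K,U)$ in \cite{OV,Ver}.

Let $Y$ be the normalization of an irreducible analytic subset of $X_k$ of
dimension $p\geq1$, and let $\wt{Y}$ be its universal covering. We choose a lift
$\wt{Y}\to\wt{X}$ and regard the $z_j$ as functions on $\wt{Y}$. The lift is
equivariant with respect to a homomorphism $\pi_1(Y)\to\Gamma$. We denote the
image of $\pi_1(Y)$ in $U$ by $U_Y$.

\begin{lem}\label{Lem:nonconstant}
The function $z_s$ is not constant on $\wt{Y}$, and $U_Y\neq\{1\}$.
\end{lem}

\begin{proof}
The action of $\Gamma$ on $\mbb{H}$ by $w\mapsto\sigma_s(u)w+\sigma_s(a)$ is
free. If $z_s$ were constant, $\pi_1(Y)\to\Gamma$ would therefore be trivial. All
the $z_j$ would descend to the compact space $Y$ and be constant, contrary to
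$p\geq1$. If $U_Y$ were trivial, then $y_s=\im z_s$ would descend to $Y$, and
$z_s$ would be constant by the maximum principle.
\end{proof}

\begin{prop}\label{Prop:curves}
If $s\geq3$, then $X_k$ contains no curves.
\end{prop}

\begin{proof}
For $p=1$ the lemma gives $\int_Y\omega>0$, although $\omega$ is exact.
\end{proof}

\subsection{Subvarieties of arbitrary dimension}

We come to the main result. For $X(K,U)$ it was proved by Ornea, Verbitsky and
Vuletescu~\cite{OVV}, from whom we take the idea of putting an affine structure
on a subvariety of minimal dimension. In our situation $y_1$ and $y_2$ change
sign, so they do not define semipositive forms. We use instead a flow lying over
the horocycles in the variable $z_s$.

\begin{thm}\label{Thm:simple}
Suppose that $s\geq3$ and that $K=\mbb{Q}(u)$ for all $u\in U\setminus\{1\}$.
Then every proper analytic subset of $X_k$ is finite.
\end{thm}

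\begin{proof}
Take an irreducible analytic subset of $X_k$ of minimal positive dimension $p$,
and keep the notation introduced above. We have to show that $p=n$. By
Proposition~\ref{Prop:curves} we know that $p\geq2$. By minimality, every proper
analytic subset of $Y$ is finite.

We call a holomorphic function $g$ on $\wt{Y}$ \emph{multiplicative} if
$g\circ\gamma=\rho(\gamma)g$ for a character $\rho$ of $\pi_1(Y)$. Since $Y$ has
no hypersurfaces, such a function vanishes either identically or nowhere.

\smallskip
\emph{Step 1: Affine coordinates on $\wt{Y}$.}
By Lemma~\ref{Lem:nonconstant} there is a set $I$ of $p$ indices, containing $s$,
such that $\bigwedge_{j\in I}dz_j$ is not identically zero on the regular part of
$\wt{Y}$. The zero set of this form is $\pi_1(Y)$-invariant. If it were not
empty, it would define a hypersurface in the regular part of $Y$, which would
extend across the finite singular set by the Remmert--Stein theorem. Hence
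$z_I=(z_j)_{j\in I}$ is locally biholomorphic at all regular points.

It follows that the fibers of $z_I$ are discrete. Thus $z_I$ restricts to a
finite map from a neighborhood $W$ of any point $q\in\wt{Y}$ onto a ball, such
that $W\setminus\{q\}$ is an unramified covering of the punctured ball. The
latter is simply-connected since $p\geq2$, and $W\setminus\{q\}$ is connected by
normality. So the map has degree one and is biholomorphic. Therefore $Y$ is
smooth, and $z_I$ is a system of local coordinates at every point of $\wt{Y}$.

Let $Z$ be the holomorphic vector field $\partial/\partial z_s$ of this
coordinate system. If $g$ is multiplicative with character $\rho$, then $Zg$ is
multiplicative with character $\rho/\sigma_s$. In the same way, $g_j:=Zz_j$ is
multiplicative with character $\sigma_j/\sigma_s$ for $j=1,\dotsc,n$. Note that
$g_s=1$.

\smallskip
\emph{Step 2: The field $Z$ annihilates every multiplicative function $g$.}
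Otherwise $h:=Zg/g$ is nowhere zero and has character $\sigma_s^{-1}$. Then
$-\log|h|-\log y_s$ descends to $Y$, and its $dd^c$ equals $\omega\geq0$. By the
maximum principle $\omega$ vanishes on $Y$. This contradicts
Lemma~\ref{Lem:nonconstant}.

\smallskip
\emph{Step 3: The functions $g_1,\dotsc,g_s$ are real-valued.}
Consider the real vector field $R:=Z+\ol{Z}$. The field $y_sR$ descends to $Y$
and is therefore complete. Since $y_s$ is positive and constant along its
orbits, $R$ is complete on $\wt{Y}$. By Step~2 each $g_j$ is constant along the
orbits of $R$. So the orbit $q(\tau)$ through a point $q$ satisfies
\begin{equation}\label{Eqn:Orbit}
z_j\bigl(q(\tau)\bigr)=z_j(q)+\tau g_j(q)\qquad\text{for all }\tau\in\mbb{R}.
\end{equation}
For $3\leq j\leq s$ the inequality $y_j>0$ forces $\im g_j(q)=0$.

Suppose that $\im g_j(q)\neq0$ for $j=1$ or $j=2$. Then $g_j$ has no zeros, and
$|g_j|\,y_s\,e^{-\varphi_j}$ descends to a positive continuous function on the
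compact manifold $Y$. As $g_j$ and $y_s$ are constant along the orbit,
$\varphi_j$ is bounded on it. On the other hand, the orbit projects to a complete
line in $B$ on which $y_3,\dotsc,y_s$ are constant. Along this line $\theta$ is
bounded and $r$ tends to infinity. Since $\alpha_j>0$, Lemma~\ref{Lem:lines} and
Proposition~\ref{Prop:phi} imply that $\varphi_j$ tends to infinity, a
contradiction.

\smallskip
\emph{Step 4: Density of a general orbit.}
By Step~3 the vector $\mathbf{g}(q):=(g_1(q),\dotsc,g_n(q))$ belongs to $E$.
By~\eqref{Eqn:Orbit}, the image in $\wh{X}$ of the orbit through $q$ is a linear
winding with direction $\mathbf{g}(q)$ in one of the tori $\{b\}\times T$.

Let $\xi\in K\setminus\{0\}$. The real-analytic function
\begin{equation*}
\langle\xi,\mathbf{g}\rangle=\sum_{j\leq s}\sigma_j(\xi)g_j+
\sum_{j>s}\bigl(\sigma_j(\xi)g_j+\ol{\sigma_j(\xi)g_j}\bigr)
\end{equation*}
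is a sum of $m$ terms which transform under $\pi_1(Y)$ by the characters
$\sigma'/\sigma_s$, where $\sigma'$ runs through all embeddings of $K$. By
Lemma~\ref{Lem:nonconstant} and our hypothesis, $U_Y$ contains a primitive
element of $K$, so these characters are pairwise distinct. The term
$\sigma_s(\xi)g_s$ is not zero. Consequently $\langle\xi,\mathbf{g}\rangle$ does
not vanish identically.

Since $K$ is countable, there is $q\in\wt{Y}$ with
$\langle\xi,\mathbf{g}(q)\rangle\neq0$ for all $\xi\neq0$. By Kronecker's theorem
the corresponding winding is dense in $\{b\}\times T$. The preimage in $\wh{X}$
of our analytic subset is closed, so it contains a $T$-orbit.
Now~\eqref{Eqn:Generic} yields $p=n$.
\end{proof}

\begin{cor}
For every $n\geq4$ there is a closed smooth manifold of dimension $2n$ which
carries infinitely many pairwise non-biholomorphic, infinitesimally rigid complex
structures, none of which has a proper analytic subset of positive dimension or a
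pseudoeffective canonical bundle.
\end{cor}

\begin{proof}
Take $s=n-1$ and $t=1$, so that $m=n+1$. By weak approximation there is a monic
rational polynomial of degree $m$ with exactly $s$ real roots and with prescribed
reductions modulo finitely many primes. We prescribe them in such a way that the
Galois group contains an $m$-cycle, an $(m-1)$-cycle and a transposition, which
makes it the full symmetric group. The field $K$ generated by one root then has
no subfields besides $\mbb{Q}$ and $K$. As $1$ is the only positive unit of
$\mbb{Z}$, every admissible group $U$ satisfies the hypothesis of
Theorem~\ref{Thm:simple}.
\end{proof}

\begin{rem}
A nef line bundle on a compact complex manifold is pseudoeffective, so $K_{X_k}$
is not nef. By the formula for the maximal existence time in~\cite{TW}, the
Chern--Ricci flow on the manifolds of the corollary becomes singular in finite
time for every initial metric. There is neither a subvariety that it could
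contract nor a non-trivial holomorphic fibration whose fibers it could collapse.
\end{rem}

\subsection{Limits of the construction}\label{Subs:Extensions}

The complex structure extends across the walls because the translation group $E$
acts freely on all of $\mbb{C}^n$, and not only where $y_1\dotsm y_s\neq0$. The
manifolds of~\cite{MO} are built instead from the action
$(z,w)\mapsto(z+aw+c,w+b)$ of the real Heisenberg group on $\mbb{C}^2$. This
action has non-compact isotropy along $\{\im w=0\}$, so that these walls cannot
be crossed in the same way. It would be interesting to know whether a theorem of
Bogomolov type holds for that class.

\end{document}
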